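\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6.3in,8.8in},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Supercritical reaction-diffusion equations on manifolds]{Smoothing effects and classification of global solutions\\ for supercritical reaction-diffusion equations on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Reaction-diffusion equations. Porous medium equation. Riemannian manifolds. $\varepsilon$-regularity. Threshold solutions. Critical norm.}
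\subjclass[2020]{Primary: 35K57. Secondary: 35B44, 35B65, 35K65, 58J35.}

\begin{abstract}
We study the equation $u_t=\Delta u^m+u^p$, with $m>1$ and $p>m\frac{N+2}{N-2}$, for nonnegative data of arbitrary size and without symmetry. We prove an $\varepsilon$-regularity theorem on all manifolds of bounded geometry. No parabolic monotonicity formula is used: its place is taken by an energy truncated by means of an obstacle problem. As a consequence, the scaling critical Lebesgue norm of a solution which blows up is unbounded, with a logarithmic rate. Moreover, in $\R^N$ for data in $L^{m+1}\cap L^\infty$, and in the hyperbolic space and in uniformly convex domains for bounded, compactly supported data, every global solution eventually becomes small and is comparable with a solution of the porous medium equation. Threshold solutions blow up in finite time and continue as global weak solutions.
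\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with large nonnegative solutions of
\begin{equation}\label{pb}
\begin{cases}
u_t=\Delta u^m+u^p & \text{in } M\times(0,T),\\
u=u_0 & \text{in } M\times\{0\},
\end{cases}
\end{equation}
where $M$ is a complete, connected, noncompact Riemannian manifold of dimension $N$, with Riemannian measure $\mu$. The diffusion is degenerate and the reaction is supercritical in the sense of Sobolev:
\begin{equation}\label{range}
N\ge3,\qquad m>1,\qquad p>m\,\frac{N+2}{N-2}.
\end{equation}
The scaling critical Lebesgue exponent is $p_0:=(p-m)\frac N2$, and the last condition in \eqref{range} reads $p_0>p+m$. Besides \eqref{range}, our standing hypothesis is that $M$ has bounded geometry, that is
\[
\ell:=\min\big\{\operatorname{inj}(M),\ \|\sec\|_{L^\infty}^{-1/2}\big\}\in(0,\infty].
\]
In the results on large time behaviour we also require the Sobolev inequality
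\begin{equation}\label{S}
C_s\|y\|_{\frac{2N}{N-2}}\le\|\nabla y\|_2\qquad\text{for all } y\in C_c^\infty(M).
\end{equation}
Here and below $\|\cdot\|_s$ is the norm of $L^s$. The main examples are $\R^N$, for which $\ell=\infty$, and the hyperbolic space $\HH^N$.

\subsection{On some existing results}
Grillo, Meglioli and Punzo \cite{GMP} proved that, under \eqref{S} and for $p>m+\frac2N$, data which are small in $L^{p_0}$ generate global solutions. For other results on small data see \cite{SGKM} in $\R^N$, \cite{GMuP} on negatively curved manifolds and \cite{MOP} for doubly nonlinear diffusion. Large data, instead, blow up. Three questions are left open by this picture. Are there global solutions which never become small? What happens at the threshold between global existence and blow-up? Is boundedness of the $L^{p_0}$ norm, rather than its smallness, enough to prevent blow-up?

For $m=1$ and supercritical $p$ these questions have been answered in the Euclidean setting. Global solutions decay and threshold solutions blow up in finite time, by the work of Chou, Du and Zheng \cite{CDZ} and Blatt and Struwe \cite{BS} in convex domains, and of Souplet \cite{So} in $\R^N$. Blow-up of the critical norm is due to Miura and Takahashi \cite{MT1,MT2}, and a quadruple logarithmic rate is given in \cite{BMT}. All these papers depend on the monotonicity formula of Giga and Kohn \cite{GK}, or on a variant of it. That formula is built on the Gaussian heat kernel, and no counterpart is known for $m>1$.

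For $m>1$ the supercritical range was studied by Galaktionov and V\'azquez \cite{GV} and by Suzuki \cite{Su}, whose results on threshold behaviour concern radial solutions. To our knowledge, the three questions above were open for nonradial solutions, even in $\R^N$.

\subsection{Qualitative statements of the new results in the Riemannian setting}
We prove the following, in the whole range \eqref{range}.
\begin{itemize}
\item (See Theorem \ref{T1}) If the space-time integral of $u^{p+m}$ over $\{u\ge h\}$ is small at the scale determined by $h$, then $u\le3h$. This quantity is supercritical, and its smallness is required at one scale only.
\item (See Theorem \ref{T2}) A solution whose $L^{p_0}$ norm stays bounded is global and satisfies a quantitative smoothing estimate.
\item (See Theorem \ref{T3}) In $\R^N$, and in $\HH^N$ for compactly supported data, every global solution eventually enters the small data regime of \cite{GMP}. On a general manifold satisfying \eqref{S}, this holds below a certain energy level.
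\item (See Theorem \ref{T4}) In $\R^N$ and $\HH^N$ threshold solutions blow up in finite time, and can be continued for all times in the weak sense.
\end{itemize}

The difficulty in Theorem \ref{T1} is to localize the energy inequality. A cut-off in space produces the term $u^{m-1}|\nabla u^m|^2$, and a cut-off in the values of $u$ produces $|\nabla u^m|^4$. Neither is controlled by the energy. Instead, at each time we subtract from $u^m$ its largest minorant satisfying an inequality of B\'enilan--Crandall type \cite{BC}. This minorant solves an obstacle problem, and the remainder turns out to satisfy an energy inequality with no flux term. We then work on time slices, combining a perturbed form of Pacard's elliptic monotonicity formula \cite{Pa} with a stopping radius argument and the Fefferman--Phong inequality \cite{F}. The use of elliptic monotonicity on time slices, when a parabolic formula is missing, is known from the Landau--Lifshitz equation in low dimension, see e.g.\ \cite{Me}.

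\subsection{The case of Euclidean convex domains}
Threshold solutions were introduced by Ni, Sacks and Tavantzis \cite{NST} for the Dirichlet problem in convex domains. For supercritical exponents their construction gives unbounded global weak solutions, but does not tell whether boundedness is lost in finite or in infinite time. We show that it is lost in finite time, for every $m>1$, in uniformly convex domains and for compactly supported data (see Theorem \ref{T5}).

\subsection{Organization of the paper}
The results are stated in Section \ref{s2}. Section \ref{s3} contains the elliptic tools. In Section \ref{s4} we prove the truncated energy inequality and the smoothing estimate for approximating problems. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{s5}, Theorems \ref{T3} and \ref{T4} in Section \ref{s6}, and Theorem \ref{T5} in Section \ref{s7}.

\section{Statements of main results}\label{s2}

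\subsection{Smoothing effects and global solutions on Riemannian manifolds}

\begin{definition}\label{def}
A function $0\le u\in L^p_{loc}(M\times[0,T))$ is a very weak solution of \eqref{pb} if, for all $\varphi\in C_c^\infty(M\times[0,T))$,
\[
\int_0^T\!\!\int_M\big(u\varphi_t+u^m\Delta\varphi+u^p\varphi\big)\,d\mu\,dt+\int_Mu_0\,\varphi(\cdot,0)\,d\mu=0 .
\]
\end{definition}

For $0\le u_0\in L^\infty(M)$, by \emph{the} solution of \eqref{pb} we mean the one constructed as in \cite{GMP}. It is the increasing limit of the solutions $u^D$ of the homogeneous Dirichlet problems in smooth bounded domains $D\uparrow M$. We denote by $T=T(u_0)\in(0,\infty]$ the supremum of the times up to which it is bounded, and we call it \emph{global} if $T=\infty$. Set
\[
\tau_0:=4^{-p},\qquad \tau_h:=\tau_0h^{1-p}\quad(h>0),\qquad h_*:=(10/\ell)^{\frac2{p-m}},\qquad \kappa:=N-2\,\frac{p+m}{p-m}>0 .
\]

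\begin{theorem}\label{T1}
There exists $\varepsilon=\varepsilon(N,m,p)>0$ with the following property. Let $0\le u_0\in L^{p_0}(M)\cap L^\infty(M)$, let $h>0$, $h\ge h_*$, and let $\tau_h<t_0<T$. If
\[
\int_{t_0-\tau_h}^{t_0}\int_{\{u(t)\ge h\}}u^{p+m}\,d\mu\,dt<\varepsilon\,h^{m+1-p_0},
\]
then $u\le3h$ in $M\times[t_0-\tau_h/2,t_0]$.
\end{theorem}

\begin{theorem}\label{T2}
Let $0\le u_0\in L^{p_0}(M)\cap L^\infty(M)$, and put
\[
\mathcal M(t):=1+\sup_{t/2\le s\le t}\ \sup_{\lambda>0}\ \lambda^{p_0}\mu\{u(s)\ge\lambda\}.
\]
There exist $C,b>0$, depending only on $N,m,p$, such that
\begin{equation}\label{smooth}
\|u(t)\|_\infty\le C\big(t^{-\frac1{p-1}}+h_*\big)\exp\Big(C\,\mathcal M(t)^b\,\|u(t)\|_{p_0}^{p_0}\Big)\qquad\text{for all } t\in(0,T).
\end{equation}
In particular, if $T<\infty$ then, for some $c=c(N,m,p)>0$ and all $t$ close to $T$,
\begin{equation}\label{lograte}
\sup_{s\le t}\|u(s)\|_{p_0}^{p_0}\ge c\,|\log(T-t)|^{\frac1{b+1}} .
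\end{equation}
\end{theorem}

Now let $0\le u_0\in L^{m+1}(M)\cap L^\infty(M)$, and let $U$ solve $U_t=\Delta U^m$ with $U(0)=u_0$. We say that $u$ is \emph{diffusive} if it is global, $\|u(t)\|_{p_0}\to0$ as $t\to\infty$, and for some $B\ge1$
\begin{equation}\label{diff}
U(x,t)\le u(x,t)\le B^2\,U(x,B^{m-1}t)\qquad\text{for all } x\in M,\ t>0 .
\end{equation}
The energy
\[
E(t):=\frac12\int_M|\nabla u^m|^2\,d\mu-\frac m{p+m}\int_Mu^{p+m}\,d\mu
\]
is nonincreasing outside a null set of times. For a global solution we denote its limit by $E_\infty$.

\begin{theorem}\label{T3}
Assume \eqref{S}. Let $0\le u_0\in L^{m+1}(M)\cap L^\infty(M)$, and suppose that $u$ is global. Then $u$ is diffusive in each of the following cases:
\begin{itemize}
\item[(i)] $M=\R^N$;
\item[(ii)] $M=\HH^N$ and $u_0$ has compact support;
\item[(iii)] $E_\infty<c_*\ell^{\kappa}$, where $c_*>0$ depends only on $N,m,p,C_s$.
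\end{itemize}
\end{theorem}

\begin{theorem}\label{T4}
Let $M$ and $0\le u_0\in L^{m+1}(M)\cap L^\infty(M)$, $u_0\not\equiv0$, be as in {\rm(i)} or {\rm(ii)}. Let $u_\lambda$ be the solution with datum $\lambda u_0$. There exists $\lambda^*\in(0,\infty)$ such that $u_\lambda$ is diffusive for $\lambda<\lambda^*$, and blows up in finite time for $\lambda\ge\lambda^*$.

The function $u^*:=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is a very weak solution in $M\times[0,\infty)$ which extends $u_{\lambda^*}$. If $M=\R^N$, then $\|u^*(t)\|_\infty\le Ct^{-1/(p-1)}$ for all large $t$.
\end{theorem}

\begin{remark}
Theorem \ref{T3} needs the supercriticality of $p$. In $\R^N$, for $m+\frac2N<p<m\frac{N+2}{N-2}$, there are compactly supported global self-similar solutions \cite[Chapter IV]{SGKM}, and their $L^{p_0}$ norm is constant. For $p=m\frac{N+2}{N-2}$ and $N>2(m+1)$, the Aubin--Talenti functions give stationary solutions in $L^{m+1}$.

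On a general manifold some restriction like (iii) is necessary. Indeed, the warped product $\R\times_{\cosh r}\mathbb S^{N-1}$ satisfies our hypotheses, and minimization among functions of $r$ gives a positive stationary solution in $L^{m+1}\cap L^\infty$ for every $p>m$.
\end{remark}

\begin{remark}
Estimate \eqref{lograte} shows that the upper limit of $\|u(t)\|_{p_0}$ as $t\to T$ is infinite. We do not prove that the full limit is infinite, as is known for $m=1$ \cite{MT2}. If $\mathcal M$ is bounded, however, \eqref{smooth} gives $\|u(t)\|_{p_0}^{p_0}\ge c|\log(T-t)|$ for all $t$ close to $T$.
\end{remark}

\subsection{Euclidean convex domains}

\begin{theorem}\label{T5}
Let $\mathcal O\subset\R^N$ be a smooth bounded convex domain whose boundary has positive principal curvatures. Consider \eqref{pb} in $\mathcal O$, with $u=0$ on $\partial\mathcal O$, and let $0\le u_0\in L^\infty(\mathcal O)$, $u_0\not\equiv0$, have compact support. If $u$ is global, then it is diffusive.

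Moreover, there exists $\lambda^*\in(0,\infty)$ such that the solution with datum $\lambda u_0$ is global if and only if $\lambda<\lambda^*$.
\end{theorem}

Throughout the proofs we write
\[
v=u^m,\qquad a=mu^{m-1},\qquad q=\frac pm,\qquad \alpha=\frac2{q-1},
\]
so that $v_t=au_t$, $u^{p+m}=v^{q+1}$ and $\kappa=N-2-2\alpha$. We omit $d\mu$ and $dt$ from most integrals.

\section{Auxiliary results for elliptic problems}\label{s3}

In this section and in the next one we assume that $\ell\ge10$, and $D\subset M$ is a smooth bounded domain. Constants never depend on $M$ or $D$. Balls of radius at most $5$ are uniformly bi-Lipschitz to Euclidean balls. If $d$ is the distance from the centre of such a ball, Hessian comparison gives
\begin{equation}\label{hess}
\nabla X=\operatorname{Id}+O(d^2),\qquad\text{where } X:=d\,\nabla d .
\end{equation}

The following is the Fefferman--Phong inequality \cite{F}, carried over to $M$ by normal coordinates and a partition of unity.

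\begin{lemma}\label{FP}
Let $1<s<N/2$ and $W\ge0$. If $\int_{B_r(x)}W^s\le\eta\,r^{N-2s}$ for all $x\in M$ and $r\le1$, then
\[
\int_MWy^2\le C(N,s)\,\eta^{1/s}\int_M\big(|\nabla y|^2+y^2\big)\qquad\text{for all } y\in H^1(M).
\]
\end{lemma}

The next proposition replaces the embedding of $H^1$ into $L^{q+1}$, which fails in our range.

\begin{proposition}\label{slice}
Let $K_0\ge1$. Let $v\in C^\infty(\overline D)$ satisfy $v<1$ within distance $5$ of $\partial D$, and put $a=mv^{1-1/m}$ and $f=\Delta v+v^q$. Suppose that $v=v_1+v_2$, with $v_i\in W^{2,s}(D)$ for all $s<\infty$, and set $\Omega=\{v_2>0\}$. Assume that, for a bounded function $z$,
\begin{gather*}
0<v_1\le K_0,\qquad v_2\ge0,\qquad -\Delta v_1\le K_0\qquad\text{in } D,\\
|\Delta v_1|\le K_0,\qquad |f-z|\le K_0(1+v)\qquad\text{in }\Omega .
\end{gather*}
Define the measure $\sigma$ and the number $A$ by
\[
d\sigma=\Big[\big(az^2+(1+a^{-1})|\nabla v_2|^2\big)\one_\Omega+v^{q+1}\one_{\{v>1\}}\Big]d\mu,\qquad A=\sigma(D).
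\]
Then there exist $\gamma=\gamma(N,q)>0$ and $C=C(N,m,p,K_0)$ such that
\[
\int_{\{v>2K_0+2\}}v^{q+1}\le CA^{1+\gamma}.
\]
\end{proposition}

\begin{proof}
The left-hand side is at most $A$, so we may assume that $A$ is positive and small. Put
\[
R=A^{\frac1{2\kappa}},\qquad \nu=\frac2{q+1}\min\Big\{2\alpha,\kappa,\frac12\Big\},\qquad\Sigma=\{v>2K_0+2\}.
\]
For $x\in\Sigma$ define the stopping radius
\[
r_x=\sup\big\{r\in(0,R]:\ \sigma(B_r(x))>r^{\kappa-1/2}\big\},\qquad\sup\emptyset:=0 .
\]
Since $r_x^\kappa\le A$, we have $r_x\le R^2$. In Steps 1--3 the point $x\in\Sigma$ is fixed, balls are centred at $x$, and $r_x<r\le R$.

\smallskip\noindent\emph{Step 1: rough bounds.}
Test $-\Delta v_1\le K_0$ with $v_1^{1/m}\zeta^2$, where $\zeta$ is a cut-off between $B_r$ and $B_{2r}$. This gives $\int_{B_r}v_1^{1/m-1}|\nabla v_1|^2\le Cr^{N-2}$. As $v_1\le\min\{v,K_0\}$, we get
\begin{equation}\label{cacc}
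\int_{B_r}(1+a^{-1})|\nabla v_1|^2\le Cr^{N-2}=Cr^{\kappa+2\alpha}.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{hold}
r^{-\kappa-2}\int_{B_r}v^2\le C\Big(r^{-\kappa}\int_{B_r}v^{q+1}\Big)^{\frac2{q+1}} .
\end{equation}
Hence the quantity
\[
\Theta(r):=r^{-\kappa}\int_{B_r}\Big[az^2\one_\Omega+(1+a^{-1})\big(|\nabla v_1|^2+|\nabla v_2|^2\big)+v^{q+1}+\frac{1+v^2}{r^2}\Big]
\]
satisfies, by the definitions of $r_x$ and $R$,
\begin{equation}\label{theta}
\Theta(r)\le Cr^{-1/2},\qquad\Theta(R)\le CR^\nu .
\end{equation}

Fix a smooth nonincreasing function $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\phi=\varphi(d/r)$ and $\omega=r\partial_r\phi\ge0$, so that $\nabla\phi=-\omega X/d^2$. Write $Xv=\langle X,\nabla v\rangle$. We claim that
\begin{equation}\label{err}
r^{-\kappa}\Big|\int fv\,\phi\Big|+r^{-\kappa}\Big|\int f\,(Xv)\,\phi\Big|\le Cr^\nu .
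\end{equation}
Integration by parts and \eqref{cacc} show that $\int v_1\Delta v_1\,\phi$ and $\int(Xv_1)\Delta v_1\,\phi$ are $O(r^{N-2})$. Almost everywhere outside $\Omega$, the functions $v$ and $v_1$ agree together with their first and second derivatives. Therefore, a.e.\ in $B_r$,
\[
|fv-v_1\Delta v_1|+|f\,Xv-(Xv_1)\Delta v_1|\le C\big(|z|\one_\Omega+1+v\big)\big(v+r|\nabla v_1|+r|\nabla v_2|\big).
\]
By Young's inequality and $v^2/a\le1+v^2$, the integral of the right-hand side over $B_r$ is at most $Cr^{\kappa+1}\Theta(r)$. So \eqref{err} follows from \eqref{theta}.

\smallskip\noindent\emph{Step 2: almost monotonicity.}
Let a prime denote $r\frac d{dr}$, and set
\begin{gather*}
\mathsf G=r^{-\kappa}\int|\nabla v|^2\phi,\qquad\mathsf P=r^{-\kappa}\int v^{q+1}\phi,\\
\mathsf H=r^{-\kappa}\int v^2\frac\omega{d^2},\qquad\mathsf B=r^{-\kappa}\int v\,(Xv)\frac\omega{d^2},\qquad\mathsf Q=r^{-\kappa}\int(Xv)^2\frac\omega{d^2}.
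\end{gather*}
We integrate by parts in the two integrals in \eqref{err}, and also in $\mathsf H'$, where $\omega'=-X\omega$. The errors due to \eqref{hess} are $O(r^2\Theta(r))=O(r^\nu)$. Since $\frac{N-2-\kappa}2=\frac{N-\kappa}{q+1}=\alpha$, we obtain
\begin{align*}
\mathsf G-\mathsf P&=\mathsf B+O(r^\nu),\\
\Big(\frac{\mathsf G}2-\frac{\mathsf P}{q+1}\Big)'&=\alpha(\mathsf G-\mathsf P)+\mathsf Q+O(r^\nu),\\
\mathsf H'&=2\alpha\mathsf H+2\mathsf B+O(r^\nu).
\end{align*}
Thus $\mathsf E:=\frac12\mathsf G-\frac1{q+1}\mathsf P+\frac\alpha2\mathsf H$ satisfies
\[
\mathsf E'=r^{-\kappa}\int(Xv+\alpha v)^2\frac\omega{d^2}+O(r^\nu)\ge-Cr^\nu ,
\]
and \eqref{theta} yields $\mathsf E(r)\le CR^\nu$. For a fixed $\lambda\in(\frac1{q+1},\frac12)$, the first and third identities give
\[
\mathsf E=\frac\lambda2\,\mathsf H'+\Big(\frac12-\lambda\Big)(\mathsf G+\alpha\mathsf H)+\Big(\lambda-\frac1{q+1}\Big)\mathsf P+O(r^\nu).
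\]
Consequently, for some $c>0$,
\begin{equation}\label{ode}
\mathsf H'+c\,(\mathsf H+\mathsf P)\le CR^\nu\qquad\text{in }(r_x,R].
\end{equation}

\smallskip\noindent\emph{Step 3: density bounds.}
For $r_x<r\le R/4$, integration of \eqref{ode} over $[r,4r]$ gives
\[
r^{-\kappa}\int_{B_r}v^{q+1}\le C\,\mathsf H(r)+CR^\nu .
\]
If $r_x>0$, we take $r=5r_x$ and estimate $\mathsf H(r)$ by \eqref{hold}. As $\frac2{q+1}<1$, the left-hand side is bounded by a constant. Since $\sigma(B_{r_x})\ge r_x^{\kappa-1/2}$ and $r_x\le R^2$, it follows that
\begin{equation}\label{bad}
\int_{B_{5r_x}(x)}v^{q+1}\le Cr_x^\kappa\le CR\,\sigma(B_{r_x}(x)).
\end{equation}
If $r_x=0$, we use that $\mathsf H(0^+)=0$, because $v$ is bounded. Then \eqref{ode} gives $\mathsf H\le CR^\nu$ in $(0,R]$, whence
\begin{equation}\label{good}
\int_{B_r(x)}v^{q+1}\le CR^\nu r^\kappa\qquad\text{for all } r\le R/4 .
\end{equation}

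\smallskip\noindent\emph{Step 4: conclusion.}
Let $\Sigma_0=\{x\in\Sigma:r_x=0\}$, which is relatively closed in $\Sigma$. By \eqref{bad} and Vitali's covering lemma, $\int_{\Sigma\setminus\Sigma_0}v^{q+1}\le CRA$.

Let $W=v^{q-1}\one_{\Sigma_0}$ and $s=\frac{q+1}{q-1}$, so that $N-2s=\kappa$. The hypothesis of Lemma \ref{FP} holds with $\eta=CR^\nu$. For $r\le R/8$ this follows from \eqref{good}, and for larger $r$ from $\int W^s\le A=R^{2\kappa}$. The function $y=(v_2-1)_+$ has compact support in $D$, and it satisfies $y\ge v/2$ in $\Sigma$ and $\int(|\nabla y|^2+y^2)\le A$. Hence
\[
\int_{\Sigma_0}v^{q+1}\le4\int Wy^2\le CR^{\nu/s}A .
\]
Since $R$ is a positive power of $A$, the proof is complete.
\end{proof}

The decomposition $v=v_1+v_2$ will come from an obstacle problem.

\begin{lemma}\label{obst}
Let $g_0:[0,\infty)\to[0,\infty)$ be bounded, continuous and nondecreasing, with $g_0(y)/y$ nonincreasing. For $0<v\in C^\infty(\overline D)$ the class
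\[
\mathcal K(v)=\big\{y\in H^1(D)\cap C(\overline D):\ 0\le y\le v,\ \ -\Delta y\le g_0(y)\big\}
\]
has a largest element $v_1$. It belongs to $W^{2,s}(D)$ for all $s<\infty$, and
\[
v_1=v\ \text{ on }\partial D,\qquad-\Delta v_1=g_0(v_1)\ \text{ in }\{v_1<v\},\qquad|\Delta v_1|\le\|\Delta v\|_\infty+\|g_0\|_\infty .
\]
Moreover, $-\Delta(\vartheta v_1)\le g_0(\vartheta v_1)$ for every $\vartheta\in(0,1]$.
\end{lemma}

\begin{proof}
Put $y_0=v$, and let $y_{j+1}$ solve the classical obstacle problem
\[
\min\{v-y,\ \Delta y+g_0(y_j)\}=0\ \text{ in } D,\qquad y=v\ \text{ on }\partial D .
\]
It is known (see \cite{KS}) that $y_{j+1}$ is the largest $y\le v$ with $-\Delta y\le g_0(y_j)$, and that $|\Delta y_{j+1}|\le\|\Delta v\|_\infty+\|g_0\|_\infty$. By induction the sequence is nonincreasing, and each term lies above all elements of $\mathcal K(v)$, among which is $0$. It therefore converges in $C^1(\overline D)$ and weakly in $W^{2,s}(D)$, and its limit has the stated properties. The last assertion follows from $\vartheta g_0(y)\le g_0(\vartheta y)$.
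\end{proof}

\section{Energy and smoothing estimates for approximating problems}\label{s4}

We first adapt the scaling argument of \cite{BC}.

\begin{lemma}\label{scal}
Let $0\le u\le H$ solve $u_t=\Delta u^m+u^p$ in $D\times(0,t_0)$, with a constant boundary value. Let
\[
\beta'=H^{p-1}(\beta^p-\beta^m),\quad\beta(0)\ge1,\qquad s(t)=\int_0^t\beta^{m-1}.
\]
Then $\beta(t)u(x,s(t))$ is a supersolution as long as it is defined. If $u$ is smooth for $t>0$, then
\[
u_t\ge-\frac{c_H}{(m-1)(1-e^{-c_Ht})}\,u,\qquad\text{where } c_H=(p-m)H^{p-1}.
\]
\end{lemma}

\begin{proof}
The supersolution inequality reduces to $\beta'u\ge(\beta^p-\beta^m)u^p$. By comparison, $\beta(t)u(x,s(t))\ge u(x,t)$, with equality if $\beta(0)=1$. Differentiating with respect to $\beta(0)$ at $1$, we get $e^{c_Ht}u+\frac{m-1}{c_H}(e^{c_Ht}-1)u_t\ge0$.
\end{proof}

In the rest of this section $\delta\in(0,1)$, and $u\in C^\infty(\overline D\times[0,\tau_0])$ satisfies
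\begin{equation}\label{appr}
\begin{gathered}
u_t=\Delta u^m+u^p,\qquad u\ge\delta,\qquad u=\delta\ \text{ on }\partial D,\\
u<1\ \text{ within distance $5$ of }\partial D .
\end{gathered}
\end{equation}
Constants depend only on $N,m,p$. We put $t_j=j\tau_0/8$ for $j=1,\dots,8$, and
\[
P_1(t)=\int_{\{u(t)>1\}}u^{p+m},\qquad Y=\int_0^{\tau_0}P_1(t)\,dt .
\]
By the choice of $\tau_0$, a solution of $y'=y^p$ with $0\le y(0)\le2$ increases by at most $1$ in time $\tau_0$.

\begin{proposition}\label{step}
There exist $K>2$ and $\gamma_1,C>0$ such that, if $Y\le1$, then
\[
\int_{t_3}^{t_6}\int_{\{u>K\}}u^{p+m}\le C\,Y^{1+\gamma_1}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a bounded solution close to $u$.}
Test the equation with $\one_{\{u>1\}}$ and with $(u-1)_+^m$, multiplied by a cut-off in time. We find
\begin{equation}\label{trunc}
\int_D\big[(u-1)_++(u-1)_+^{m+1}\big]\le CY\qquad\text{for } t\in[t_1,t_8].
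\end{equation}
Let $\bar u$ solve the same Dirichlet problem for $t>t_1$, with $\bar u(t_1)=\min\{u(t_1),1\}$. Then $\delta\le\bar u\le\min\{u,2\}$, and
\[
\frac d{dt}\int_D(u-\bar u)\le\int_D(u^p-\bar u^p)\le C\int_D(u-\bar u)+P_1 .
\]
Gronwall's lemma gives $\int_D(u-\bar u)\le CY$. Using \eqref{trunc} on $\{u>2\}$, we conclude that
\begin{equation}\label{close}
\int_D(1+v)(u-\bar u)\le CY\qquad\text{for } t\in[t_1,t_8].
\end{equation}
By Lemma \ref{scal} there is a constant $\Lambda\ge2^{p-1}\frac{p-m}{m-1}$ such that $\bar u_t+\Lambda\bar u\ge0$ for $t\in[t_2,t_7]$. From now on $t$ belongs to this interval.

\smallskip\noindent\emph{Step 2: the decomposition.}
Let
\[
S(y)=\Lambda y^{1/m}+y^q,\qquad g_0(y)=S(\min\{y,2^m\}),\qquad g=S-g_0,\qquad G(y)=\int_0^yg .
\]
The lower bound on $\Lambda$ ensures that $g_0$ satisfies the hypotheses of Lemma \ref{obst}. For a function $y$ of $(x,t)$ we write $\dot y=y_t+m\Lambda y$. Setting $z=u_t+\Lambda u$, we have
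\[
z=\Delta v+g_0(v)+g(v),\qquad\dot v=az .
\]
Let $v_1(t)$ be the largest element of $\mathcal K(v(t))$, and put $v_2=v-v_1$ and $\Omega=\Omega(t)=\{v_2(t)>0\}$.

Since $\Delta\bar u^m+g_0(\bar u^m)=\bar u_t+\Lambda\bar u\ge0$, we have $v_1\ge\bar u^m$. It follows that $v_2\le a(u-\bar u)$, and that $\varrho:=g_0(v)-g_0(v_1)$ satisfies $0\le\varrho\le C(u-\bar u)$. So \eqref{close} gives
\begin{equation}\label{small}
\int_D\Big(\frac{v_2^2}a+a\varrho^2+(1+v)\varrho\Big)\le CY .
\end{equation}
Almost everywhere outside $\Omega$ we have $\Delta v=\Delta v_1\ge-g_0(v)$. Hence
\begin{equation}\label{eqv2}
-\Delta v_2=\big(g(v)+\varrho-z\big)\one_\Omega,\qquad z\ge g(v)\ge0\ \text{ a.e.\ in } D\setminus\Omega .
\end{equation}
If $v(x,t)>1$, then $B_1(x)\subset D$. As $-\Delta v_1\le C$, the mean value inequality and \eqref{trunc} give $v_1(x,t)\le C(1+\int_{B_1(x)}v)\le C$. Thus the hypotheses of Proposition \ref{slice} hold at every time, with $K_0=K_0(N,m,p)$, which we take larger than $2^m$.

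\smallskip\noindent\emph{Step 3: monotonicity of $v_1$.}
Since $v$ is smooth and positive, $v(t)\ge e^{-L|t-s|}v(s)$ for some $L$ depending on $u$. By the last assertion of Lemma \ref{obst} and maximality, $v_1$ satisfies the same inequality. Hence $v_1$ and $v_2$ are Lipschitz in time. Being bounded in $W^{2,2}(D)$, they are also continuous with values in $H^1(D)$.

For $s<t$ let $\vartheta=e^{-m\Lambda(t-s)}$. For fixed $s$, the function $y(t)=\vartheta v_1(s)$ satisfies
\[
\partial_t\big(y^{1/m}\big)=-\Lambda y^{1/m}\le\Delta y+g_0(y)-\Lambda y^{1/m}\le\Delta y+y^q .
\]
The parabolic comparison principle gives $y(t)\le v(t)$, so that $y(t)\in\mathcal K(v(t))$. Therefore
\begin{equation}\label{mono}
\vartheta v_1(s)\le v_1(t),\qquad\text{and so}\qquad\dot v_1\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 4: the truncated energy inequality.}
In $\Omega(t)$ we have, by \eqref{mono},
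\[
-\Delta v_1(t)=g_0(v_1(t))\ge g_0(\vartheta v_1(s))\ge-\Delta(\vartheta v_1(s)).
\]
Multiplying by $v_2(t)$, we get $\int\langle\nabla v_2(t),\nabla(v_1(t)-\vartheta v_1(s))\rangle\ge0$. Since $\vartheta\le1$, it follows that
\begin{align*}
\tfrac12\|\nabla v_2(t)\|_2^2-\tfrac12\|\nabla v_2(s)\|_2^2&\le\int_D\big\langle\nabla v_2(t),\nabla(v_2(t)-\vartheta v_2(s))\big\rangle\\
&\le\int_D\big\langle\nabla v_2(t),\nabla(v(t)-\vartheta v(s))\big\rangle .
\end{align*}
We divide by $t-s$ and let $s\uparrow t$. On $\partial D$ we have $\dot v>0$, while the outer normal derivative of $v_2$ is nonpositive. So, in the sense of distributions,
\[
\frac d{dt}\,\frac12\|\nabla v_2\|_2^2\le\int_D\langle\nabla v_2,\nabla\dot v\rangle\le\int_\Omega\big(g(v)+\varrho-z\big)\,az .
\]
The sign of $z$ outside $\Omega$, see \eqref{eqv2}, gives
\[
\int_\Omega g(v)\,az\le\int_Dg(v)\,\dot v=\frac d{dt}\int_DG(v)+m\Lambda\int_Dg(v)v .
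\]
Set
\[
\mathcal E(t)=\frac12\|\nabla v_2\|_2^2-\int_DG(v),\qquad\mathcal D(t)=\int_\Omega az^2 .
\]
By Young's inequality and \eqref{small}, we have proved that
\begin{equation}\label{energy}
\mathcal E'+\tfrac12\mathcal D\le C(Y+P_1).
\end{equation}

\smallskip\noindent\emph{Step 5: gradient estimates for $v_2$.}
For $\beta\in\{\frac1m,1\}$ let
\[
\Phi(\xi,\eta)=\frac1m\int_0^\eta(\xi+y)^{\frac1m-1}y^\beta\,dy,\qquad\xi>0,\ \eta\ge0 .
\]
Then $\Phi_\xi\le0\le\Phi_\eta$, and by homogeneity $\xi\Phi_\xi+\eta\Phi_\eta=(\beta+\frac1m)\Phi\ge0$. Using $\dot v_1\ge0$ twice, we get
\[
\partial_t\Phi(v_1,v_2)\le\Phi_\xi\dot v_1+\Phi_\eta\dot v_2\le\Phi_\eta\dot v=z\,v_2^\beta .
\]
Test \eqref{eqv2} with $(v_2+\epsilon)^\beta-\epsilon^\beta$ and let $\epsilon\to0$. In view of \eqref{small}, this yields
\[
\frac d{dt}\int_D\Phi(v_1,v_2)+\beta\int_\Omega v_2^{\beta-1}|\nabla v_2|^2\le\int_D(g(v)+\varrho)v_2^\beta\le C(Y+P_1).
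\]
Now $0\le\Phi(v_1,v_2)\le v^\beta(u-\bar u)$, and $a^{-1}\le v_2^{1/m-1}$ in $\Omega$. Integrating in time and using \eqref{close}, we obtain
\begin{equation}\label{grad}
\int_{t_2}^{t_7}\int_\Omega(1+a^{-1})|\nabla v_2|^2\le CY .
\end{equation}
In particular $\int_{t_2}^{t_7}|\mathcal E|\le CY$. Hence $|\mathcal E|\le CY$ at some time in $[t_2,t_3]$ and at some time in $[t_6,t_7]$. Then \eqref{energy} gives
\begin{equation}\label{diss}
\sup_{[t_3,t_6]}\mathcal E\le CY,\qquad\int_{t_3}^{t_6}\mathcal D\le CY .
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.}
Testing \eqref{eqv2} with $v_2$, we find
\[
\int_D\big(g(v)v_2-2G(v)\big)\le2\mathcal E+\int_\Omega zv_2 .
\]
The integrand on the left vanishes where $u\le2$. Elsewhere it is at least $cv^{q+1}-C$, because $v_2\ge v-K_0$ and $q>1$. Moreover $\mu\{u>2\}\le CY$ by \eqref{trunc}. Thus, by \eqref{small} and \eqref{diss}, for $t\in[t_3,t_6]$
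\[
P_2(t):=\int_{\{u>2\}}u^{p+m}\le CY+C\sqrt{Y\mathcal D(t)},\qquad\text{and so}\qquad\int_{t_3}^{t_6}P_2^2\le CY^2 .
\]
Let $K^m=2K_0+2$, and let $A(t)$ be the quantity in Proposition \ref{slice}. By \eqref{grad} and \eqref{diss}, $\int_{t_3}^{t_6}A\le CY$. By Proposition \ref{slice}, the times at which $A\le Y^{1/2}$ contribute at most $CY^{1+\gamma/2}$ to the integral to be estimated. The remaining times form a set of measure at most $CY^{1/2}$. By the Cauchy--Schwarz inequality and the bound on $P_2$, they contribute at most $CY^{5/4}$.
\end{proof}

To iterate this estimate we use the scaling of the equation. For $h>0$, \emph{normalizing the level $h$} means dividing $u$ by $h$, multiplying time by $h^{p-1}$, and multiplying the metric tensor by $h^{p-m}$. The equation is preserved. The measure is multiplied by $h^{p_0}$, while distances and $\ell$ are multiplied by $h^{(p-m)/2}$. If $h\ge1$, the conditions \eqref{appr} are preserved, with $\delta/h$ in place of $\delta$.

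\begin{proposition}\label{epsreg}
There exists $\varepsilon>0$ such that, if $Y\le\varepsilon$, then $u\le3$ in $D\times[\tau_0/2,\tau_0]$.
\end{proposition}

\begin{proof}
Enlarge $K$ so that $K^{1-p}\le1/8$. Let $t\in J:=[7\tau_0/16,9\tau_0/16]$. For $n\ge1$ let $I_n$ be the interval with centre $t$ and length $\tau_0K^{n(1-p)}$, and put
\[
Y_0=Y,\qquad Y_n=K^{n(p_0-m-1)}\int_{I_n}\int_{\{u>K^n\}}u^{p+m}.
\]
We have $I_1\subset[t_3,t_5]$, and $I_{n+1}$ lies in the middle quarter of $I_n$. After normalizing the level $K^n$, Proposition \ref{step} gives $Y_{n+1}\le CY_n^{1+\gamma_1}$ whenever $Y_n\le1$. For small $\varepsilon$ it follows that $Y_n\le(C\varepsilon^{\gamma_1})^n\varepsilon$. We cover $J$ by at most $CK^{n(p-1)}$ intervals of the form $I_n$, and sum over $n$. For $s=(N+2)(p+1)$ and $\varepsilon$ small enough, we obtain
\[
\int_J\int_{\{u>1\}}u^s\le1 .
\]

We conclude by De Giorgi's iteration. Let $k_j=2-2^{-j}$ and $J_j=[\tau_0/2-2^{-j}\tau_0/16,\,9\tau_0/16]$. Let $y_j=(u-k_j)_+$, and let $Z_j$ be the measure of $\{u>k_j\}\cap(D\times J_j)$. Testing the equation with $y_j$ times a cut-off in time, we get
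\[
\sup_{J_{j+1}}\|y_j\|_2^2+\int_{J_{j+1}}\|y_j\|_{H^1}^2\le C2^j\int_{J_j}\int_{\{u>k_j\}}u^{p+1}\le C2^jZ_j^{\frac{N+1}{N+2}} .
\]
The parabolic embedding into $L^{2(N+2)/N}$ gives $Z_{j+1}\le C^{j+1}Z_j^{1+1/N}$. Since $Z_0\le\varepsilon$, we have $Z_j\to0$ if $\varepsilon$ is small. So $u(\tau_0/2)\le2$, and the claim follows by comparison with $y'=y^p$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{s5}

We use some standard properties of bounded solutions, see \cite{DB,V}. They are continuous for $t>0$, up to the boundary in the case of $u^D$. By bounded geometry, $u$ is uniformly continuous in $M\times I$ for each compact interval $I\subset(0,T)$. As $\|u(t)\|_{p_0}$ is bounded on $I$, it follows that $u(x,t)\to0$ as $x\to\infty$, uniformly for $t\in I$.

Let $u^{D,\delta}$ be the solution in $D$ with initial datum $u_0+\delta$ and boundary value $\delta$. It satisfies $u^{D,\delta}\ge\delta$, so it is smooth in $\overline D$ for $t>0$. As $\delta\downarrow0$ it decreases to $u^D\le u$, uniformly in $\overline D\times I$ by Dini's theorem. Here one first truncates the source above the range of $u$; the truncation is inactive for small $\delta$.

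\begin{proof}[Proof of Theorem \ref{T1}]
Normalize the level $h$, and translate time so that the interval under consideration is $[0,\tau_0]$. Since $h\ge h_*$, we now have $\ell\ge10$, and the hypothesis reads $\int_0^{\tau_0}\int_{\{u\ge1\}}u^{p+m}<\varepsilon$. If $D$ is large, then $u\le1/2$ within distance $5$ of $\partial D$. For small $\delta$, therefore, $u^{D,\delta}$ satisfies \eqref{appr} and $Y\le\varepsilon$. We apply Proposition \ref{epsreg}, and let $\delta\downarrow0$ and then $D\uparrow M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
As in \cite{BMT}, we show that each scale at which $\varepsilon$-regularity fails contributes to the critical norm at time $t$. In our case this is a consequence of positivity. Let $H=\|u(t)\|_\infty$ and $h_1=\max\{h_*,(2\tau_0/t)^{1/(p-1)}\}$, and write $\mathcal M=\mathcal M(t)$. We may suppose that $H>3h_1$.

Fix $h\in(h_1,H/3)$ and normalize this level, so that $[t-\tau_h,t]$ becomes $[0,\tau_0]$. On this interval we still have $\lambda^{p_0}\mu\{u\ge\lambda\}\le\mathcal M$. Let $Z$ be the measure of $\{u\ge1\}\cap(M\times[0,\tau_0])$. By Theorem \ref{T1}, for every $L\ge1$,
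\[
\varepsilon\le\int_0^{\tau_0}\!\!\int_{\{u\ge1\}}u^{p+m}\le L^{p+m}Z+C\mathcal ML^{p+m-p_0}.
\]
Choosing $L$ so that the last term equals $\varepsilon/2$, we get $Z\ge c\,\mathcal M^{-(p+m)/(p_0-p-m)}$.

Testing the equation with $y=(u-\frac12)_+$, and using $p+1<p_0$, gives $\int_0^{\tau_0}\|y\|_{H^1}^2\le C\mathcal M$. Cover $M$ by unit balls $B^i$ with bounded overlap, and put $\mu_i(s)=\mu(B^i\cap\{u(s)\ge1\})$. The local Sobolev inequality gives $\mu_i^{1-2/N}\le C\|y\|_{H^1(B^i)}^2$. Hence $Z\le C\mathcal M\sup_{i,s}\mu_i(s)^{2/N}$. So there exist $x\in M$ and $s_0\in[0,\tau_0]$ such that
\[
\mu\big(B_1(x)\cap\{u(s_0)\ge1\}\big)\ge c\,\mathcal M^{-b_0},\qquad b_0=\frac{Np_0}{2(p_0-p-m)} .
\]

The function $\underline u=\min\{u,1\}$ is a supersolution of the porous medium equation. With $d=\operatorname{dist}(x,\cdot)$, the function $\phi=(4-d^2)_+^3$ satisfies $\Delta\phi\ge-C\phi$. Therefore
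\[
\frac d{ds}\int\underline u\,\phi\ge\int\underline u^m\Delta\phi\ge-C\int\underline u\,\phi ,
\]
and so $\int_{B_2(x)}\underline u(\tau_0)\ge c\,\mathcal M^{-b_0}$. It follows that $\mu\{u(\tau_0)>\beta\}\ge\beta$, with $\beta=c'\mathcal M^{-b_0}$.

In the original variables this says that $\mu\{u(t)>\beta h\}\ge\beta h^{-p_0}$ for all $h\in(h_1,H/3)$. Hence
\[
\|u(t)\|_{p_0}^{p_0}=p_0\int_0^\infty\lambda^{p_0}\mu\{u(t)>\lambda\}\,\frac{d\lambda}\lambda\ge\beta^{p_0+1}\log\frac H{3h_1},
\]
which is \eqref{smooth} with $b=b_0(p_0+1)$. If $T<\infty$, comparison with $y'=y^p$ gives $H\ge[(p-1)(T-t)]^{-1/(p-1)}$. Then \eqref{lograte} follows by Chebyshev's inequality.
\end{proof}

\section{Estimates for global solutions}\label{s6}

In this section \eqref{S} holds and $0\le u_0\in L^{m+1}\cap L^\infty$. Generic constants may depend on $u$. Set
\[
w=u^{\frac{m+1}2},\qquad c_m=\frac{4m}{(m+1)^2},\qquad\mathcal I(t)=\|w(t)\|_2^2,\qquad P(t)=\int_Mu^{p+m}.
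\]
The usual energy relations hold for a.e.\ $s<t$:
\begin{equation}\label{en}
\frac{\mathcal I'}{m+1}=P-\|\nabla v\|_2^2=\frac{q-1}{q+1}P-2E,\qquad c_m\int_s^t\|w_t\|_2^2\le E(s)-E(t).
\end{equation}
They are obtained from $u^{D,\delta}$, as are the Pohozaev relations used below. In these relations $u_tv$ stands for $\frac2{m+1}ww_t$, and $u_t\nabla v$ for $c_mw_t\nabla w$. In the limit $w_t$ converges weakly in $L^2$ away from $t=0$, while $\nabla v$ and, if $u_0\in L^2$, $\nabla w$ converge strongly. Indeed, their $L^2$ norms converge, as one sees by testing the equation with $v$ and with $u$.

\begin{lemma}\label{smalldata}
There exists $\varepsilon_1=\varepsilon_1(N,m,p,C_s)>0$ such that, if $\|u(s_0)\|_{p_0}<\varepsilon_1$ for some $s_0<T$, then $u$ is diffusive.
\end{lemma}

\begin{proof}
By \cite[Lemma 4.1]{GMP}, if $\varepsilon_1$ is small, then for $t>s_0$ the $L^{p_0}$ and $L^{m+1}$ norms of $u(t)$ do not exceed their values at $s_0$. Under \eqref{S} the porous medium semigroup $\mathcal S_t$ satisfies (see \cite{BG,V})
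\begin{equation}\label{pme}
\|\mathcal S_ty\|_\infty\le Ct^{-\theta_k}\|y\|_k^{2k\theta_k/N},\qquad\theta_k=\frac N{N(m-1)+2k},\quad k\in\{m+1,p_0\}.
\end{equation}
Note that $\theta_{m+1}>\theta_{p_0}=\frac1{p-1}$. Bounding the source by $\|u\|_\infty^{p-1}u$, we get by comparison
\begin{equation}\label{cmp}
u(t)\le\beta(t)\,\mathcal S_{\int_s^t\beta^{m-1}}\,u(s),\qquad\text{where }\beta(t)=\exp\int_s^t\|u\|_\infty^{p-1}.
\end{equation}
If $s\ge s_0$ and $u(s)\le H$, then $u\le2H$ on $[s,s+\tau_H]$. So \eqref{cmp} and \eqref{pme} with $k=p_0$ give $u(s+\tau_H)\le H/2$, provided $\varepsilon_1$ is small. By iteration, $T=\infty$ and $\|u(t)\|_\infty\le Ct^{-1/(p-1)}$.

Now \eqref{cmp} with $s=t/2$, and \eqref{pme} with $k=m+1$, give $\|u(t)\|_\infty\le Ct^{-\theta_{m+1}}$. Thus $\|u(t)\|_{p_0}\to0$, and $B:=\exp\int_0^\infty\|u\|_\infty^{p-1}$ is finite. Finally, \eqref{diff} follows from \eqref{cmp} with $s=0$, because $t^{1/(m-1)}U(t)$ is nondecreasing \cite{BC}.
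\end{proof}

\begin{lemma}\label{glob}
Let $u$ be global. Then $E_\infty\ge0$, and $\mathcal I(t)\le Ct$ for $t\ge1$. For every $\tau>0$ there are intervals $I_j=[s_j,s_j+\tau]$, with $s_j\to\infty$, such that
\[
\int_{I_j}\!\int_M\big(w_t^2+|ww_t|\big)\to0,\qquad\lim_j\frac1\tau\int_{I_j}P=\lim_j\frac1\tau\int_{I_j}\|\nabla v\|_2^2=\frac{2(q+1)}{q-1}E_\infty .
\]
\end{lemma}

\begin{proof}
The first claim is the concavity argument of \cite{LS}. Suppose that $E(s)<0$, and let $F(t)=-E(s)+c_m\int_s^t\|w_t\|_2^2$. By \eqref{en},
\[
\mathcal I'\ge(m+1)(q+1)F,\qquad(\mathcal I')^2\le\frac4{c_m}\,\mathcal IF' .
\]
Hence $F'/F\ge\frac{p+m}{m+1}\,\mathcal I'/\mathcal I$, and so $\mathcal I'\ge c\,\mathcal I^{(p+m)/(m+1)}$. This is impossible for a global solution.

Thus $E\ge0$ and $\int_1^\infty\|w_t\|_2^2<\infty$, which gives $\mathcal I(t)\le Ct$. Since the harmonic series diverges, we can choose $s_j\to\infty$ such that $s_j\int_{I_j}\|w_t\|_2^2\to0$. The limits now follow from the Cauchy--Schwarz inequality and \eqref{en}.
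\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Cases {\rm(i)} and {\rm(iii)}.} Suppose that $E_\infty<c_0h^{p+m-p_0}$ for some positive $h\ge h_*$, where $c_0=c_0(N,m,p,C_s)$ is small. Take the intervals of Lemma \ref{glob} with $\tau=\tau_h$. For large $j$ Theorem \ref{T1} applies, and $u\le3h$ on the second half of $I_j$. At some time in that half,
\[
\|u\|_{p_0}^{p_0}\le(3h)^{p_0-p-m}P\le C(N,m,p)\,c_0 .
\]
So $u$ is diffusive, by Lemma \ref{smalldata}. If $\ell<\infty$ we take $h=h_*$, for which $h^{p+m-p_0}=(\ell/10)^\kappa$. If $\ell=\infty$, as in $\R^N$, every sufficiently small $h$ is admissible.

\smallskip\noindent\emph{Case {\rm(ii)}.} By (iii), it suffices to prove that $E_\infty=0$. Let $r$ be the distance from a point $o$, let balls be centred at $o$, and let $\operatorname{supp}u_0\subset B_{R_0}$. Take the intervals of Lemma \ref{glob} with $\tau=1$. By the Poincar\'e inequality of $\HH^N$,
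\begin{equation}\label{bd}
\int_{I_j}\big(\|v\|_{H^1}^2+P\big)\le C,\qquad\sup_{s,t\in I_j}\|w(t)-w(s)\|_2\to0 .
\end{equation}

We first show that $v$ is uniformly small at infinity. If $r(y)<r(x)-2R_0$, then $B_{R_0}$ lies on the same side as $y$ of the hyperplane bisecting $x$ and $y$. Apply Aleksandrov's reflection argument to $u^D$, with $D$ a large ball centred at $o$. It gives $u(x,t)\le u(y,t)$. On the other hand, by \eqref{bd}, the mean of $w(t)^2$ over $B_L$ is at most $C\mu(B_L)^{-(m+1)/(p+m)}$ for $L\ge1$ and $t\in I_j$. Hence there is a decreasing function $\varpi$, independent of $j$, such that
\begin{equation}\label{tail}
v\le\varpi(r)\quad\text{for } r\ge2R_0+2,\ t\in I_j,\qquad\varpi(r)\to0\ \text{ as } r\to\infty .
\end{equation}

By \eqref{bd} and Rellich's theorem, along a subsequence $v(\cdot,s_j+\cdot)$ converges in $L^k_{loc}(\HH^N\times[0,1])$, for all $k<q+1$. The limit $V\in H^1(\HH^N)$ does not depend on time, and it solves $-\Delta V=V^q$ in the sense of distributions. Fix $\beta\in(\frac N2,N-1)$ and $0<\epsilon<\beta(N-1-\beta)$. For large $r$ we have $-\Delta V\le\epsilon V$ by \eqref{tail}, whereas $-\Delta e^{-\beta r}\ge\epsilon e^{-\beta r}$. Also, $\epsilon$ is below the bottom $(N-1)^2/4$ of the spectrum. Testing with $(V-Ce^{-\beta r})_+$ outside a large ball, we conclude that
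\begin{equation}\label{decay}
V\le Ce^{-\beta r}\qquad\text{for large } r .
\end{equation}

We now use a Pohozaev identity. Let $\psi=\cosh r$, so that $\nabla^2\psi=\psi\operatorname{Id}$. For large $L$ let $\phi$ be a smooth radial cut-off between $B_L$ and $B_{L+1}$. Multiply the equation by $(\langle\nabla\psi,\nabla v\rangle+\frac{N-2}2\psi v)\phi$ and integrate. We obtain
\begin{multline*}
\int_{I_j}\!\int\Big[\Big(\frac{N-2}2-\frac N{q+1}\Big)v^{q+1}+\frac{N(N-2)}4v^2\Big]\psi\phi\\
\le Ce^L\int_{I_j}\!\int_{B_{L+1}\setminus B_L}\big(|\nabla v|^2+v^2+v^{q+1}\big)+C_L\int_{I_j}\!\int_{B_{L+1}}|w_t|\,(w+|\nabla w|).
\end{multline*}
The coefficient of $v^{q+1}$ on the left is positive, by \eqref{range}. Testing the equation with $u$ times a cut-off, and using \eqref{bd}, shows that $\int_{I_j}\int_{B_{L+1}}|\nabla w|^2\le C_L$. So the last term tends to $0$ as $j\to\infty$.

In $B_{L+2}\setminus B_{L-1}$ we have $v\le1$. Testing the equation with $v$ times a cut-off, we bound the first term on the right by $Ce^L\int_{I_j}\int_{B_{L+2}\setminus B_{L-1}}v^2+o(1)$. By \eqref{decay}, this has upper limit at most $Ce^{(N-2\beta)L}$. Using \eqref{bd} and \eqref{tail} outside $B_L$, we arrive at
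\[
\limsup_{j\to\infty}\int_{I_j}P\le Ce^{(N-2\beta)L}+C\varpi(L)^{q-1}.
\]
We let $L\to\infty$, and Lemma \ref{glob} gives $E_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By comparison, the set $\mathcal G$ of those $\lambda>0$ for which $u_\lambda$ is global is an interval. It contains all small $\lambda$, by Lemma \ref{smalldata}.

The interval $\mathcal G$ is bounded. Indeed, $u_\lambda(\lambda^{1-m})\ge\lambda U(1)\ge\lambda\chi^{1/m}$ for some $0\le\chi\in C_c^\infty(M)$, $\chi\not\equiv0$. For large $\lambda$ the datum $\lambda\chi^{1/m}$ has negative energy, so by Lemma \ref{glob} its solution is not global.

The interval $\mathcal G$ is open. If $\lambda\in\mathcal G$, then by Theorem \ref{T3} we have $u_\lambda\le H$ for all times, and $\|u_\lambda(t)\|_{p_0}<\varepsilon_1/2$ for $t\ge s_0$, with suitable $H$ and $s_0$. In Lemma \ref{scal} take $\beta(0)>1$ so close to $1$ that $\beta(s_0)<2$. Applying that lemma to the Dirichlet approximations, we get
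\[
u_{\beta(0)\lambda}(t)\le\beta(t)\,u_\lambda(s(t))\qquad\text{for } t\le s_0 .
\]
As $s(s_0)\ge s_0$, Lemma \ref{smalldata} shows that $\beta(0)\lambda\in\mathcal G$. Thus $\mathcal G=(0,\lambda^*)$, with $0<\lambda^*<\infty$.

In Definition \ref{def} take as $\varphi$ a high power of a cut-off function. Since $p>m>1$, Young's inequality bounds $\iint u_\lambda^p\varphi$ uniformly in $\lambda<\lambda^*$. By monotone convergence, $u^*$ is a very weak solution for all times. Exchanging the increasing limits in $\lambda$ and $D$ shows that $u^*=u_{\lambda^*}$ before the blow-up time.

Finally, let $M=\R^N$, and fix $0<s_1<T(\lambda^*u_0)$. By \eqref{en} on $(0,s_1)$, both $\mathcal I(s_1)$ and $\operatorname{ess\,sup}_{t>s_1}E(t)$ are bounded uniformly in $\lambda<\lambda^*$. As in Lemma \ref{glob}, we get $\mathcal I(t)\le Ct$, and then $\int_{t/2}^tP\le Ct$ for $t\ge2s_1$, uniformly in $\lambda$. Choose $h$ so that $\tau_h=t/2$. Then $h^{m+1-p_0}=c\,t^{(p_0-m-1)/(p-1)}$, and the last exponent is larger than $1$. So Theorem \ref{T1} gives $u_\lambda(t)\le Ct^{-1/(p-1)}$ for all $t$ beyond a time independent of $\lambda$.
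\end{proof}

\section{Proof of Theorem \ref{T5}}\label{s7}

Relations \eqref{en} and Lemmas \ref{smalldata} and \ref{glob} hold in $\mathcal O$, with the same proofs. Let $u$ be global. Since $\mathcal O$ has finite measure, \eqref{en} gives $\mathcal I'\ge c\,\mathcal I^{(p+m)/(m+1)}-C$ for $t\ge1$. Hence $\mathcal I$ is bounded, for otherwise it would blow up in finite time.

Next we bound $u$ near the boundary by moving planes, as in \cite{NST}. By uniform convexity, every cap of $\mathcal O$ of sufficiently small height is reflected into $\mathcal O$ and does not meet $\operatorname{supp}u_0$. By comparison, in such a cap $u$ does not exceed its reflection. Consequently, each point $x$ close enough to $\partial\mathcal O$ is the vertex of a truncated cone of fixed size in $\mathcal O$, on which $u(\cdot,t)\ge u(x,t)$. Thus $u(x,t)^{m+1}\le C\,\mathcal I(t)$. So there exist $d_0,H_0>0$ such that $u\le H_0$ within distance $d_0$ of $\partial\mathcal O$, for all times.

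Fix $h\ge2H_0$ with $5h^{-(p-m)/2}\le d_0$. After normalizing this level, the functions $u^{\mathcal O,\delta}$ satisfy \eqref{appr} for small $\delta$, with $M=\R^N$. Hence the statement of Theorem \ref{T1} holds for $u$ at the level $h$.

Assume, as we may, that $0\in\mathcal O$. Take the intervals of Lemma \ref{glob} with $\tau=1$, and multiply the equation by $x\cdot\nabla v+\frac{N-2}2v$. By convexity the boundary term has a favourable sign, so that
\[
\Big(\frac{N-2}2-\frac N{q+1}\Big)\int_{I_j}P\le C\int_{I_j}\!\int_{\mathcal O}|w_t|\,(w+|\nabla w|).
\]
Testing the equation with $u$ shows that $\int_{I_j}\|\nabla w\|_2^2$ is bounded. Hence the right-hand side tends to $0$, and $E_\infty=0$. The first part of the proof of Theorem \ref{T3} now shows that $u$ is diffusive. The assertion on $\lambda^*$ follows as in the proof of Theorem \ref{T4}. \qed

\end{document}
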